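\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bH}{\mathbf H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
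\newcommand{\sH}{\mathsf H}
\newcommand{\sK}{\mathsf K}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sR}{\mathsf R}
\newcommand{\sS}{\mathsf S}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathrm d}
\newcommand{\cut}[1]{\|#1\|_{\square}}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\df}{def}

\begin{document}

\title{Min--max free energies of mean-field spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider mean-field spin glasses whose spins are divided among several players. The players move in turn, and each one either maximizes or minimizes the energy. We prove that the value per site of such a game converges, for any number of moves, at zero or positive temperature, and with no convexity assumption on the covariance function. The limit is the value of a deterministic game between planted models, whose rules are given by finite-dimensional Hamilton--Jacobi equations. Mattis interactions and nonlinear functions of the local fields are allowed. As an application, we obtain the limit of the min--max of a two-species Sherrington--Kirkpatrick Hamiltonian.
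\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Preamble}

This paper shows that zero-sum games played on a mean-field spin glass have a limit value, and identifies it. The number of moves is arbitrary, each player may act at any temperature, and the covariance function need not be convex.

A basic example is the two-species model with Mattis fields
\begin{equation}\label{e.simple}
E_N(\sigma,\tau)=\frac1{\sqrt N}\sum_{i,j=1}^N\big(W_{ij}\sigma_i\tau_j+W'_{ij}\sigma_i\sigma_j+W''_{ij}\tau_i\tau_j\big)+\sum_{i=1}^N\big(\chi^1_i\sigma_i+\chi^2_i\tau_i\big).
\end{equation}
Here $\sigma,\tau\in\{-1,1\}^N$, the couplings are independent standard Gaussian variables, and the $\chi^1_i,\chi^2_i$ are independent uniform signs.

\begin{theorem}\label{t.basic}
Almost surely, $N^{-1}\min_\sigma\max_\tau E_N(\sigma,\tau)$ converges to a deterministic constant. This constant is given by the variational formula \eqref{e.V}, with the data described in Section~\ref{ss.concrete}.
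\end{theorem}

When all players maximize, one recovers the usual ground-state energy or free energy. For convex covariance functions, its limit is the Parisi formula \cite{Gue,Tal,Pan}. For non-convex ones, Mourrat \cite{Mou} proved a one-sided bound, and Chen and Issa \cite{CI} identified the limit at high temperature, with a general Mattis interaction. Their paper is the starting point of ours. The limit has since been found at all temperatures, first for multi-species Ising models \cite{CIM,BM}. For general vector spins, Ho \cite{Ho} proved convergence, and Chen, Ho and Issa \cite{CHI} gave a formula. These last two works are the closest to the present one. They rest on a log-concavity argument, which they credit to Aronow and Lopatto, and which uses the convexity of the log-partition function in the disorder. A min--max is neither convex nor concave in the disorder.

Min--max problems for spin systems were studied with the replica method by Varga \cite{Var}, and more recently by Ichikawa and Hukushima \cite{IH}. The rigorous results that we know of require a tractable inner problem. Gaussian comparison handles bilinear convex--concave problems \cite{TOH}. If the inner maximum factorizes over the sites, one obtains a perceptron model, for which see \cite{OAI,CM}. In \eqref{e.simple}, the inner problem is a Sherrington--Kirkpatrick ground state, in an external field chosen by an adversary who knows the couplings. We know of no earlier proof that the limit exists in such a case.

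Let us describe the proof. We record a move as a coloring of the sites. Its \emph{type} is the empirical law of the colors and of the local fields that they create. Resampling the disorder conditionally on these fields gives a planted model, which asymptotically depends only on the type. We show that any move, however it depends on the disorder, can be completed with finitely many auxiliary colors so that this resampling barely changes the value of the rest of the game. The game thus becomes a game on types. A type can be played when its planted model is at relative entropy $o(N)$ from the previous one. Whether this holds is a question of Bayes-optimal inference, and we answer it with a Hamilton--Jacobi equation.

Several ideas come from elsewhere. The induction on the number of moves is modeled on the zero--one law of Shelah and Spencer for sparse random graphs \cite{SS,BS}. Quiet planting originates in \cite{AC,KZ}, and iterated conditioning on local fields in \cite{Bol}. Section~\ref{s.onesided} uses the link between superconcentration and multiple valleys \cite{Cha}, its derivation from symmetry \cite{Eld}, and Subag's observation that orthogonal replicas improve concentration \cite{Sub}. Lemma~\ref{l.super} is akin to the reduction of symmetric polynomials to trees in \cite{MW}. Our Hamilton--Jacobi equation has the form found by Chen, Mourrat and Xia for tensor inference \cite{CMX}, on a shrinking domain as in \cite{BKMMZ,CM}. Their convex selection principle is not available here, and we replace it by one based on monotonicity of the gradient.

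\subsection{Setting}\label{ss.setting}

We write $a\cdot b$ and $|a|$ for the Euclidean inner product and norm of vectors, matrices and tensors, and $\preceq$ for the order on symmetric matrices. Shannon entropy is denoted by $\Ent$ and relative entropy by $\KL$.

Fix $p\ge2$. For $W\in(\R^N)^{\otimes p}$, set
\[
\cut W=N^{-\frac{p+1}2}\max_{|u_r|_\infty\le1}W\cdot u_1\otimes\dots\otimes u_p,\qquad
\|W\|_*=N^{-\frac12}\max_{|u_r|\le1}W\cdot u_1\otimes\dots\otimes u_p .
\]
Then $\cut W\le\|W\|_*\le|W|/\sqrt N$. The letter $B$ denotes a tensor with independent standard Gaussian entries, independent of everything else. The Sudakov--Fernique inequality gives $\E\|B\|_*\le p^{3/2}$.

\subsubsection*{Colorings and types}
An \emph{alphabet} is a nonempty finite set $\cA$, and a \emph{coloring} is an element $x\in\cA^N$. Let $1_a\in\R^N$ be the indicator of the class $\{i:x_i=a\}$. For $r\in[p]$ and $\alpha\in\cA^{p-1}$, let $u\otimes_r1_\alpha$ be the tensor product of $1_{\alpha_1},\dots,1_{\alpha_{p-1}}$ with $u$ inserted in position $r$. We use the same notation for other families of vectors. The \emph{local fields} $g_i=(g_i^{r,\alpha})_{r,\alpha}$ and the type of $(x,W)$ are
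\[
g_i^{r,\alpha}(x,W)=N^{-\frac{p-1}2}\,W\cdot(e_i\otimes_r1_\alpha),\qquad \tp(x,W)=\frac1N\sum_{i=1}^N\delta_{(x_i,\,g_i(x,W))}.
\]
In general, consider the law $\mu$ of a pair $(\mathsf a,\mathsf g)\in\cA\times\R^{[p]\times\cA^{p-1}}$ with $\E|\mathsf g|^2<\infty$. Put $n_a=\P(\mathsf a=a)$, and $n_\alpha=\prod_jn_{\alpha_j}$ for a tuple $\alpha$. We call $\mu$ a \emph{type on $\cA$} if $\mathsf g^{r,\alpha}=0$ whenever $n_\alpha=0$, and if for each $\gamma\in\cA^p$ the number
\[
b_\gamma=\E\big[\mathbf 1_{\{\mathsf a=\gamma_r\}}\,\mathsf g^{r,(\gamma_j)_{j\ne r}}\big]
\]
does not depend on $r$. For $\mu=\tp(x,W)$, this is the block sum $N^{-(p+1)/2}\,W\cdot1_{\gamma_1}\otimes\dots\otimes1_{\gamma_p}$.

The distance $d$ between two types is the $1$-Wasserstein distance between the laws of $e_{\mathsf a}\otimes(1,\mathsf g)$. Thus $n_a$ and $b_\gamma$ are Lipschitz functions of the type. A type on $\cA\times\cB$ has a \emph{marginal} on $\cA$, obtained by forgetting the $\cB$-color and summing the fields over the $\cB$-components of $\alpha$.

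\subsubsection*{The game}
Fix alphabets $\cB_0,\dots,\cB_n$, inverse temperatures $\beta_1,\dots,\beta_n\in[-\infty,\infty]\setminus\{0\}$, and a bounded Lipschitz function $\cG$ of types on $\cB_0\times\dots\times\cB_n$. For $y^k\in\cB_k^N$, define
\begin{equation}\label{e.game}
\begin{aligned}
\Phi_n(y^0,\dots,y^n,W)&=\cG\big(\tp((y^0,\dots,y^n),W)\big),\\
\Phi_{k-1}(y^0,\dots,y^{k-1},W)&=\frac1{\beta_kN}\log\sum_{y^k\in\cB_k^N}\exp\big(\beta_kN\Phi_k(y^0,\dots,y^k,W)\big).
\end{aligned}
\end{equation}
The second line means a maximum over $y^k$ if $\beta_k=+\infty$, and a minimum if $\beta_k=-\infty$. Let $L>0$ be any Lipschitz constant of $\Phi_n$ in $W$ for $\cut\cdot$, valid for all $N$ and all colorings. It exists by \eqref{e.fields} below.

The coloring $y^0=y^0_N$ is deterministic, and its color frequencies converge to some $(n_a)_{a\in\cB_0}$. Let $\mu_0$ be the type on $\cB_0$ with these frequencies under which the $\mathsf g^{r,\alpha}$ are independent $\mathcal N(0,n_\alpha)$ variables, independent of the color.

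\subsubsection*{The Hamilton--Jacobi equation of a type}
Let $\nu$ be a type on $\cC=\cA\times\cB$. Let $(\mathsf c,\mathsf g)$ have law $\nu$, and let $\mathsf a$ be the $\cA$-component of $\mathsf c$. Put $\cC_+=\{c:n_c>0\}$ and $\cE=[p]\times\cC_+^{p-1}$. For $\gamma\in\cC_+^p$ and $(r,\alpha)\in\cE$, set
\[
\hat b_\gamma=b_\gamma/\sqrt{n_\gamma},\qquad \hat{\mathsf g}^{r,\alpha}=\big(\mathsf g^{r,\alpha}-\E[\mathsf g^{r,\alpha}\,|\,\mathsf c]\big)/\sqrt{n_\alpha}.
\]
The \emph{cost} of $\nu$ is
\[
J(\nu)=\tfrac12|\hat b|^2+\E\KL\big(\Law(\hat{\mathsf g}\,|\,\mathsf c)\,\big\|\,\mathcal N(0,I)\big)\in[0,\infty].
\]
For a matrix $q$ acting on $\R^{\cE}\oplus\R^{\cC_+}$, we write $q_{\cE}$ and $q_{\cC}$ for its diagonal blocks, and we define the polynomial
\[
\sH(q)=\Theta\cdot q^{\otimes p}\Theta,\qquad
\Theta=\sum_{\gamma\in\cC_+^p}\hat b_\gamma\,e_{\gamma_1}\otimes\dots\otimes e_{\gamma_p}+\sum_{(r,\alpha)\in\cE}e_{(r,\alpha)}\otimes_re_\alpha .
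\]
Let $\cD=\{(t,h):t\ge0,\ h\succeq0,\ tI+h_\cE\prec I\}$, and let $P_\cE$ be the projection on $\R^\cE$. For $(0,h)\in\cD$, let $Y$ be Gaussian given $(\mathsf c,\mathsf g)$, with mean $h\,(\hat{\mathsf g},e_{\mathsf c}/\sqrt{n_{\mathsf c}})$ and covariance $h-hP_\cE h$. Consider
\begin{equation}\label{e.hj}
\begin{cases}
\partial_tu-\sH(\nabla_hu)=0&\text{in the interior of }\cD,\\
u(0,h)=2\,\E\KL\big(\Law(Y\,|\,\mathsf a)\,\big\|\,\mathcal N(0,h)\big).
\end{cases}
\end{equation}
Proposition~\ref{p.hj} shows that \eqref{e.hj} has a unique solution, in the sense of Definition~\ref{d.sol}, and that when $J(\nu)<\infty$ the following limit exists and is finite:
\[
\sR_\cA(\nu)=\tfrac12\lim_{t\uparrow1}u(t,0).
\]

\subsection{Main results}

Let $\mu$ be a type of finite cost on $\cA$. An \emph{extension of $\mu$ by $\cB$} is a type $\nu$ of finite cost on $\cA\times\cB\times\cB'$, for some alphabet $\cB'$, whose marginal on $\cA$ is $\mu$. Writing $(\mathsf a,\mathsf b,\mathsf b')$ for its color, we set
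\[
\sK(\nu)=\sR_\cA(\nu)-J(\mu),\qquad \sS(\nu)=\Ent(\mathsf b\,|\,\mathsf a)+\sR_\cA(\nu)-\sR_{\cA\times\cB}(\nu).
\]
We will see that $\sK(\nu)\ge0$. It measures how visible the planting of $\nu$ is on top of $\mu$, while $\sS(\nu)$ is the entropy per site of the planted move given the disorder.

We define $V_k(\mu)$ for types $\mu$ of finite cost whose alphabet has $\cB_0\times\dots\times\cB_k$ as a factor. Let $V_n(\mu)$ be the value of $\cG$ at the marginal of $\mu$ on this factor. Then, with $\nu$ ranging over the extensions of $\mu$ by $\cB_k$, and with $1/\beta_k=0$ if $\beta_k=\pm\infty$, let
\begin{equation}\label{e.V}
V_{k-1}(\mu)=
\begin{cases}
\displaystyle\sup_\nu\Big\{V_k(\nu)+\beta_k^{-1}\sS(\nu)-L\sqrt{2\sK(\nu)}\Big\}&\text{if }\beta_k>0,\\[2mm]
\displaystyle\inf_\nu\Big\{V_k(\nu)+\beta_k^{-1}\sS(\nu)+L\sqrt{2\sK(\nu)}\Big\}&\text{if }\beta_k<0.
\end{cases}
\end{equation}

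\begin{theorem}[Limit value]\label{t.main}
Almost surely and in expectation,
\[
\lim_{N\to\infty}\Phi_0(y^0,B)=V_0(\mu_0).
\]
\end{theorem}

We next state the consequence for vector spin glasses with a Mattis interaction. Let $P_k$ be a compactly supported probability measure on $\R^{D_k}$, and let $D=D_1+\dots+D_n$. Player $k$ chooses $\sigma^k\in(\supp P_k)^N$, and we view $\sigma=(\sigma^1,\dots,\sigma^n)$ as an $N\times D$ matrix with rows $\sigma_i$. Let $H_N$ be a centered Gaussian field with
\[
\E H_N(\sigma)H_N(\sigma')=N\xi\Big(\frac{\sigma^\intercal\sigma'}N\Big),\qquad \xi(a)=\sum_{l\ge1}\mathsf C_l\cdot a^{\otimes l},
\]
where the $\mathsf C_l$ are positive semi-definite and $\sum_l|\mathsf C_l|R^l<\infty$ for every $R$. Let $(\chi_i)$ be bounded i.i.d.\ vectors independent of $H_N$. Let $\mathsf m$ and $G$ be continuous functions, with values in $\R^d$ and $\R$ respectively, and put $m_N=N^{-1}\sum_i\mathsf m(\sigma_i,\chi_i)$. Define
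\[
F_{N,n}=\frac{H_N(\sigma)}N+G(m_N),\qquad F_{N,k-1}=\frac1{\beta_kN}\log\int e^{\beta_kNF_{N,k}}\,\d P_k^{\otimes N}(\sigma^k),
\]
again with a maximum or a minimum when $\beta_k=\pm\infty$.

\begin{theorem}[Vector spin glasses]\label{t.vector}
The sequence $F_{N,0}$ converges almost surely to a deterministic constant.
\end{theorem}

The constant is given by \eqref{e.V} under the finiteness assumptions of Section~\ref{ss.concrete}, and is a limit of such expressions in general. As in \cite{CI}, the freedom to choose $G$ yields a quenched large deviation principle.

\begin{corollary}[Large deviations of the magnetization]\label{c.ldp}
Assume that $\beta_1$ is finite. Let $m_N'=N^{-1}\sum_i\mathsf m'(\sigma^1_i,\chi_i)$, where $\mathsf m'$ is a continuous vector-valued function. Almost surely, under the probability measure proportional to $e^{\beta_1NF_{N,1}}\,\d P_1^{\otimes N}$, the variables $m'_N$ satisfy a large deviation principle with a deterministic rate function.
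\end{corollary}

\begin{remark}[Marginals of Gibbs measures]
Nested free energies also arise when all the $\beta_k$ are positive. For Ising spins, the choices $(\beta_1,\beta_2)=(a,1)$ and $(1,1)$ show that the R\'enyi entropy per site, of any order $a\in(0,\infty)\setminus\{1\}$, of the marginal law of $\sigma^1$ converges. This applies to the visible layer of a deep Boltzmann machine with Gaussian weights.
\end{remark}

\begin{remark}[Scope of the formula]
Formula \eqref{e.V} makes no reference to $N$, but it is not of Parisi form, and it optimizes over auxiliary alphabets of unbounded size. We do not evaluate it in closed form, and the proof gives no rate of convergence.
\end{remark}

\subsection{Spin glasses as instances of the general setting}\label{ss.concrete}

Write $\mathsf C_l=\sum_{j\le D^l}c^{l,j}(c^{l,j})^\intercal$. With independent standard Gaussian tensors $W^{l,j}$ of order $l$, we may realize the Hamiltonian as
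\begin{equation}\label{e.H}
H_N(\sigma)=\sum_{l,j}N^{-\frac{l-1}2}\,W^{l,j}\cdot\sigma^{\otimes l}c^{l,j}.
\end{equation}
Assume that $\xi$ is a polynomial, that $G$ is Lipschitz, and that the $P_k$ and the law of $\chi_1$ have finite support. Take $p\ge2$ larger than the degree of $\xi$. Split the sites into classes of asymptotically equal size, one for each pair $(l,j)$. Let $W^{l,j}$ be the contraction of the last $p-l$ slots of $B$ with the normalized indicator of the class $(l,j)$. These tensors are independent and standard Gaussian.

We condition on $(\chi_i)$, let $y^0_i$ record $\chi_i$ and the class of $i$, and take $\cB_k=\supp P_k$. Up to an error $o(\|B\|_*)$, the quantity $H_N/N$ is a fixed linear combination of block sums. The term
\[
G(m_N)+\sum_k\frac1{\beta_kN}\sum_i\log P_k(\{\sigma^k_i\})
\]
is a Lipschitz function of the color frequencies. Let $\cG$ be the sum of the two, truncated at a level that is not reached when $\|B\|_*\le p^{3/2}+1$. This event fails with exponentially small probability, and on it $F_{N,0}=\Phi_0(y^0,B)+o(1)$. The model \eqref{e.simple} is of this form, with $p=3$, $n=2$ and $(\beta_1,\beta_2)=(-\infty,+\infty)$.

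\subsection{Organization of the paper}

Section~\ref{s.obs} introduces the class of functions that we work with. Section~\ref{s.onesided} shows that, once enough local fields are revealed, resampling the rest of the disorder does not increase an ordinary free energy. Section~\ref{s.resample} turns this into a two-sided statement for nested free energies. Section~\ref{s.hj}, which does not use Sections~\ref{s.onesided} and~\ref{s.resample}, treats planted models and equation \eqref{e.hj}. Section~\ref{s.proof} proves the main results.

\section{Regularity of observables}\label{s.obs}

Let $P_x$ be the orthogonal projection of $\R^N$ on the vectors that are constant on the classes of $x$. The orthogonal projection on the span of the tensors $e_i\otimes_r1_\alpha$ is
\begin{equation}\label{e.Pi}
\Pi_x=\sum_{r=1}^pP_x^{\otimes(r-1)}\otimes I\otimes P_x^{\otimes(p-r)}-(p-1)P_x^{\otimes p}.
\end{equation}
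So $\Pi_xW$ carries the same information as the local fields. Put $P_x^\perp=I-P_x$ and $\Pi_x^\perp=I-\Pi_x$. The latter is the sum of the tensor products of $P_x$ and $P_x^\perp$ with at least two factors $P_x^\perp$. The \emph{resampled tensor} is
\[
W^x=\Pi_xW+\Pi_x^\perp B.
\]
A coloring $z=(x,y)$ with alphabet $\cA\times\cB$ is a \emph{refinement} of $x$. We write $z=xy$ and $z\succ x$. In this case $\Pi_z\Pi_x=\Pi_x$, so for fixed $z$ the tensor $(W^x)^z$ has the law of $W^x$. Let $d_H$ be the Hamming distance divided by $N$.

\begin{lemma}\label{l.proj}
There is $C=C(p,\cA)$ such that, for all $x,x'\in\cA^N$ and all $W$,
\begin{gather}
\cut{\Pi_xW}\le2p\cut W,\qquad\|\Pi_xW\|_*\le2p\|W\|_*,\label{e.Pibound}\\
C^{-1}\cut{\Pi_xW}\le\frac1N\sum_i|g_i(x,W)|\le C\cut W,\qquad\frac1N\sum_i|g_i^{r,\alpha}(x,W)|^2\le n_\alpha\|W\|_*^2,\label{e.fields}\\
d\big(\tp(x,W),\tp(x',W)\big)+\cut{\Pi_xW-\Pi_{x'}W}\le C\|W\|_*\sqrt{d_H(x,x')}.\label{e.hamming}
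\end{gather}
For each $R$, the set of all $\tp(x,W)$ with $\|W\|_*\le R$ is relatively compact in the space of types.
\end{lemma}

\begin{proof}
The map $P_x$ is a contraction in $\ell^2$ and in $\ell^\infty$, which gives \eqref{e.Pibound}. If $|u|_\infty\le1$, then $P_xu$ is a combination of the $1_a$ with coefficients in $[-1,1]$. With \eqref{e.Pi}, this gives the first inequality in \eqref{e.fields}. The other two follow by testing $W$ against $u\otimes_r1_\alpha$, and the last one implies the compactness statement.

Let $\delta=d_H(x,x')$ and $|u|_\infty\le1$. If the class $a$ of $x$ has size $N_a$, the means of $u$ over the class $a$ of $x$ and of $x'$ differ by at most $2N\delta/N_a$, when both are defined. Hence $|P_xu-P_{x'}u|^2\le2|P_xu-P_{x'}u|_1\le CN\delta$. Each $1_a$ also changes by at most $\sqrt{N\delta}$ in $\ell^2$. Multilinearity and the Cauchy--Schwarz inequality give \eqref{e.hamming}.
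\end{proof}

\begin{definition}
An \emph{observable on $\cA$} is a sequence of functions $f=f_N(x,W)$, with $x\in\cA^N$, that are invariant under simultaneous permutations of the sites in $x$ and $W$ and satisfy, for some $C$ independent of $N$,
\begin{gather*}
|f(x,0)|\le C,\qquad|f(x,W)-f(x,W')|\le C\cut{W-W'},\\
|f(x,W)-f(x',W)|\le C(1+\|W\|_*)\sqrt{d_H(x,x')}.
\end{gather*}
It is a \emph{potential} if in addition $f(x,W)=f(x,\Pi_xW)$.
\end{definition}

By Lemma~\ref{l.proj}, Lipschitz functions of the type are potentials. An observable or a potential on $\cA$ is also one on $\cA\times\cB$. Lipschitz functions of finitely many observables are observables. If $f$ is an observable on $\cA\times\cB$, then $\max_{z\succ x}f(z,W)$ and
\[
F_f(x,W)=\frac1N\log\sum_{z\succ x}e^{Nf(z,W)}
\]
are observables on $\cA$. The first argument of $F_f$ shows which part of the coloring is held fixed. With the same convention, we define
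\[
f^\circ(x,W)=\E_Bf(x,W^x),\qquad\bar f(x,W)=\frac1N\log\E_Be^{Nf(x,W^x)}.
\]
For $\rho\in[0,1)$ and $z\succ x$, we also use the Ornstein--Uhlenbeck operator on the range of $\Pi_x^\perp$,
\[
\sQ_\rho f(z,W)=\E_Bf\Big(z,\Pi_xW+\Pi_x^\perp\big(\rho W+\sqrt{1-\rho^2}B\big)\Big).
\]

\begin{lemma}
If $f$ is an observable, then $f^\circ$ and $\bar f$ are potentials. If $f$ is a potential, then so is $N^{-1}\log\sQ_\rho e^{Nf}$.
\end{lemma}

\begin{proof}
Everything follows directly from Lemma~\ref{l.proj}, except for the Hamming estimate for the exponential averages. By Jensen's inequality, $\bar f(x,W)-\bar f(x',W)$ is at most the mean of $f(x,W^x)-f(x',W^{x'})$ when the law of $B$ is tilted by $e^{Nf(x,W^x)}$. By Gaussian concentration, the tilted law has relative entropy $O(N)$, so $\|B\|_*$ has bounded mean under it. We conclude with \eqref{e.Pibound} and \eqref{e.hamming}. The argument for $\sQ_\rho$ is the same.
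\end{proof}

We will use four classical inequalities.
\begin{itemize}
\item The Gibbs, or Donsker--Varadhan, variational principle.
\item Gaussian concentration: if $f$ is $L$-Lipschitz for $\cut\cdot$, then
\begin{equation}\label{e.conc}
\overline{\zeta f}\le\zeta f^\circ+\zeta^2L^2/2\qquad(\zeta\in\R).
\end{equation}
\item Talagrand's inequality \cite{TalT}: a law at relative entropy $K$ from a standard Gaussian law can be coupled with it at mean squared distance at most $2K$.
\item Borell's reverse hypercontractivity \cite{Bor}: if $f>0$, $r\in(0,1)$ and $\rho^2=(1-r)/(1+r)$, then $\|\sQ_\rho f\|_{-r}\ge\|f\|_r$. Here $\|f\|_r=(\E_Bf(W^x)^r)^{1/r}$.
\end{itemize}

For a random pair $(x,W)$, write $\KL(W|x)=\E\KL(\Law(W|x)\,\|\,\Law(B))$. An \emph{ensemble on $\cA$} is a sequence of random pairs $(x,W)$ with $\KL(W|x)=O(N)$. By Talagrand's inequality, $\E\|W\|_*^2=O(1)$. If $(x,W)$ is an ensemble, then so is $(x,W^x)$. So is $(xy,W)$ for any random $y\in\cB^N$, since $\KL(W|xy)\le\KL(W|x)+N\log|\cB|$.

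To avoid extracting subsequences, we fix a non-principal ultrafilter $\cU$ on the integers and write
\[
\bE X=\lim_{\cU}\E X_N,\qquad\bH(y\,|\,x,W)=\lim_\cU\frac1N\Ent(y\,|\,x,W).
\]

\section{A one-sided comparison for free energies}\label{s.onesided}

\subsection{Superconcentration}

A function of $B$ that is $O(\sqrt N)$-Lipschitz for $\cut\cdot$ has variance $O(1)$. We show that its variance is $o(1)$ if it is symmetric and does not depend on the local fields. Let $B'$ be an independent standard Gaussian $N\times N$ matrix, to which we apply our notation with $p=2$. In particular $\Pi_x^\perp B'=P_x^\perp B'P_x^\perp$.

\begin{lemma}\label{l.super}
Let $x$ be a coloring with at most $K$ colors. Let $F(B,B')$ be invariant under the permutations that preserve $x$, be $K\sqrt N$-Lipschitz for $\cut\cdot$ in each argument, and depend only on $(\Pi_x^\perp B,\Pi_x^\perp B')$. Then $\Var F\le\eps_N$, where $\eps_N\to0$ depends only on $p$ and $K$.
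\end{lemma}

\begin{proof}
An \emph{edge} $e$ is the index of an entry of $B$ or $B'$. It is a tuple of $|e|\in\{p,2\}$ sites. Expand $F=\sum_\alpha c_\alpha h_\alpha$ in orthonormal Hermite polynomials, indexed by multisets $\alpha$ of edges. We call the sites that appear in $\alpha$ its vertices. We have
\[
\E[\partial_eF\,h_{\alpha-e}]=\sqrt{\alpha_e}\,c_\alpha,\qquad\sum_\alpha\alpha_ec_\alpha^2=\E(\partial_eF)^2\le K^2N^{-|e|}.
\]
Fix $\delta>0$, and call a class large if it has at least $\delta N$ sites. By the second relation, the following multisets contribute at most $C(\delta+1/N)$ to the variance: those with more than $1/\delta$ edges, those with a vertex outside the large classes, and those with an edge that repeats a site.

From now on, constants may depend on $\delta$. The nonempty multisets with at most $1/\delta$ edges and all vertices in large classes form boundedly many orbits under the symmetry group. The coefficient $c_\alpha$ is constant on each orbit. An orbit with $v$ vertices has size of order $N^v$, so that
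\begin{equation}\label{e.apriori}
c_\alpha=O(N^{-v/2}).
\end{equation}
It is enough to improve this to $O(N^{-v/2-1/4})$ when no edge repeats a site. Consider the incidence graph between the vertices and the edges of $\alpha$, counted with multiplicity.

\emph{Case 1: the incidence graph is a forest.} Then some edge $e$ has $|e|-1$ vertices that belong to no other edge. Let $e'$ range over the edges obtained from $e$ by moving each of these vertices within its class. Since $F$ is invariant under translation by the tensors $e_i\otimes_r1_{\alpha'}$, we have $\sum_{e'}\partial_{e'}F=0$. Therefore
\[
\sum_{e'}\sqrt{(\alpha-e+e')_{e'}}\;c_{\alpha-e+e'}=0.
\]
The terms in which $\alpha-e+e'$ still has $v$ vertices equal $c_\alpha$, and their number is of order $N^{|e|-1}$. For $k\ge1$, there are $O(N^{|e|-1-k})$ terms with $v-k$ vertices, and each is $O(N^{-(v-k)/2})$ by \eqref{e.apriori}. Hence $c_\alpha=O(N^{-v/2-1/2})$.

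\emph{Case 2: the incidence graph has a cycle.} Then some edge $e$ has two vertices $k_1\ne k_2$ that are connected in $\alpha-e$. For each vertex $k$, choose a set $S_k$ inside its class, so that these sets are disjoint and have a common size $m$ of order $N$. A labeling $i\in\prod_kS_k$ maps $\alpha$ to a multiset $\alpha(i)$ in the same orbit. Define a tensor $\Delta$ of order $|e|$ by
\[
\Delta_j=\sum_{i:\,e(i)=j}h_{(\alpha-e)(i)}.
\]
Let $\hat\Delta$ be $\Delta$ viewed as a matrix, with rows indexed by the label of $k_1$ and columns by the other labels of $e$. The Lipschitz assumption gives
\[
m^v|c_\alpha|\le|\E\,\nabla F\cdot\Delta|\le K\sqrt N\,\E\cut\Delta\le K\big(\E\tr(\hat\Delta\hat\Delta^\intercal)^2\big)^{1/4}.
\]
The expected trace is a sum of bounded terms over four labelings $i^1,\dots,i^4$. They satisfy $i^1=i^2$ and $i^3=i^4$ at $k_1$, and $i^2=i^3$ and $i^4=i^1$ at the other vertices of $e$. A term vanishes unless, for each edge of $\alpha-e$, each of its four images coincides with another one.

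In a nonzero term, each vertex thus has either a single label, or two labels that split $\{1,2,3,4\}$ into pairs. If every vertex had two labels, the vertices of any edge of $\alpha-e$ would induce the same pairing. This is impossible, because $k_1$ and $k_2$ are connected and induce different pairings. So there are $O(m^{2v-1})$ nonzero terms, and $c_\alpha=O(N^{-v/2-1/4})$.
\end{proof}

\subsection{Exploring the local fields}

Let $(x,W)$ be an ensemble. We construct refinements $x=x_0\prec x_1\prec\cdots$, which we call its \emph{exploration}, and write $P_m,\Pi_m$ for $P_{x_m},\Pi_{x_m}$. Given $(x_m,W)$, draw points $\omega_1,\dots,\omega_N$ independently from a finite set $\Omega_m$ of possible field values, with
\[
\P(\omega_i=\omega)\propto\exp\big(-\Lambda_m|g_i(x_m,W)-\omega|\big),
\]
and let $x_{m+1}=(x_m,(\omega_i)_i)$. The set $\Omega_m$ and the constant $\Lambda_m$ do not depend on $N$. We choose them so that
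\begin{equation}\label{e.Am}
\bE\cut{\Pi_mW-A_m}\le2^{-m},\qquad\text{where }A_m=P_{m+1}^{\otimes p}\Pi_mW.
\end{equation}
This is possible for the following reason. The tensor $\Pi_mW-A_m$ lies in the range of $\Pi_m$ and has fields $g-P_{m+1}g$, where $g=g(x_m,W)$. By \eqref{e.fields}, its norm is at most $C_mN^{-1}\sum_i|g_i-\omega_i|$. Since $N^{-1}\sum_i\E|g_i|^2$ is bounded, a large fine grid and a large $\Lambda_m$ make this small.

The function $k_m(x_m,W)=N^{-1}\log\P(x_m\,|\,x,W)$ is a potential, and
\begin{equation}\label{e.km}
F_{k_m}(x,W)=0,\qquad\bE k_m(x_m,W)=-\bH(x_m\,|\,x,W).
\end{equation}

Let $\phi$ be a potential on $\cC=\cA\times\cB\times\cB'$, and let $\theta\ge0$. With $\pi$ ranging over the laws of refinements $z=xyy'$ of $x$, define
\begin{equation}\label{e.Ftheta}
F^\theta_\phi(x,W)=\frac{1+\theta}N\log\sum_ye^{\frac N{1+\theta}F_\phi(xy,W)}=\max_\pi\Big\{\int\phi(z,W)\,\d\pi+\frac{\Ent_\pi(z)+\theta\Ent_\pi(y)}N\Big\}.
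\end{equation}
For $\theta=0$ this is $F_\phi(x,W)$.

\begin{proposition}\label{p.onesided}
Let $F=F^\theta_\phi$ and $\eps>0$. For all $m$ outside a set of density zero,
\[
\bE F(x,W^{x_m})\le\bE F(x,W)+\eps.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: relative entropy along the exploration.} Let $ND_m$ be the mean relative entropy of the law of $\Pi_m^\perp W$ given $(x_m,\Pi_mW)$, with respect to that of $\Pi_m^\perp B$. Then $ND_0\le\KL(W|x)$. Given $(x_m,\Pi_mW)$, the coloring $x_{m+1}$ is independent of $W$, so it can be added to the conditioning. By the chain rule, $N(D_m-D_{m+1})$ is the analogous relative entropy for $(\Pi_{m+1}-\Pi_m)W$ given $(x_{m+1},\Pi_mW)$. In particular $D_m$ decreases in $m$, and $\lim_\cU(D_m-D_{m+1})\to0$ as $m\to\infty$.

By Talagrand's inequality and \eqref{e.Am}, there is a standard Gaussian tensor $B^*$, independent of $(x_{m+1},\Pi_mW)$, such that
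\begin{equation}\label{e.coupling}
\bE\cut{\Pi_{m+1}W-A_m-(\Pi_{m+1}-\Pi_m)B^*}\xrightarrow[m\to\infty]{}0.
\end{equation}

\emph{Step 2: a regularized maximizer.} Let
\[
M(z)=\frac1N\sum_{c\in\cC}1_c1_c^\intercal,\qquad M(\pi)=\int M(z)\,\d\pi.
\]
These matrices are positive semi-definite, with $|M|\le1$. Fix $\lambda>0$, and subtract $\lambda|M(\pi)|^2$ from the concave functional maximized in \eqref{e.Ftheta}. If $\pi$ is a maximizer of the new functional, then its value exceeds that of any $\pi'$ by at least $\lambda|M(\pi)-M(\pi')|^2$. So all maximizers have the same matrix, which we call $M^*(W)$, and
\begin{equation}\label{e.holder}
|M^*(W)-M^*(W')|^2\le C\lambda^{-1}\cut{W-W'}.
\end{equation}
Steps 3 and 4 show that the Ces\`aro means of
\[
a_m=\bE|P_m^\perp M^*(W^{x_m})P_m^\perp|^2
\]
tend to zero.

\emph{Step 3: use of superconcentration.} Condition on $(x_{m+1},\Pi_mW)$ and set $\hat M(B)=M^*(A_m+\Pi_m^\perp B)$. Consider its Hermite component of degree $j$ in $\Pi_{m+1}B$ and degree $k$ in $\Pi_{m+1}^\perp B$. Let $w_{jk}$ be its expected squared norm, averaged also over the conditioning. Let $w'_{jk}\le w_{jk}$ be the same quantity for $P_{m+1}^\perp\hat MP_{m+1}^\perp$. We claim that, for fixed $m$ and $k\ge0$,
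\begin{equation}\label{e.w0k}
\lim_{N\to\infty}w'_{0k}=0.
\end{equation}

For $\eta\in(0,1)$, add $\eta N^{-1/2}B'\cdot M(\pi)$ to the regularized functional at the tensor $A_m+\Pi_m^\perp B$. The added term is bounded by $\eta|\cC|\cut{B'}$. Let $\hat F(B,B')$ be $\sqrt N$ times the maximum, and let $M_\eta$ be the matrix of a maximizer. Then $\nabla_{B'}\hat F=\eta M_\eta$, and $\E|M_\eta-\hat M|^2\le C\eta/\lambda$ as in \eqref{e.holder}.

The tensor $A_m$ is invariant under the permutations that preserve $x_{m+1}$. Hence Lemma~\ref{l.super} applies to $\tilde F=\E[\hat F\,|\,\Pi^\perp_{m+1}B,\Pi^\perp_{m+1}B']$, uniformly in the conditioning. The component of degree $k$ of
\[
\nabla_{B'}\tilde F=\eta\,P_{m+1}^\perp\E[M_\eta\,|\,\Pi^\perp_{m+1}B,\Pi^\perp_{m+1}B']P_{m+1}^\perp
\]
has expected squared norm at most $(k+1)\Var\tilde F\to0$. Thus $\limsup_Nw'_{0k}\le C\eta/\lambda$, and \eqref{e.w0k} follows.

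\emph{Step 4: a telescoping sum.} Fix $t\in(0,1)$, and let $B_t$ be a standard Gaussian tensor with correlation $t$ with $B$. Put
\[
U_m=\bE\big[M^*(\Pi_mW+\Pi_m^\perp B)\cdot M^*(\Pi_mW+\Pi_m^\perp B_t)\big]\in[0,1].
\]
By \eqref{e.Am}, \eqref{e.coupling} and \eqref{e.holder}, the following hold up to errors that vanish as $m\to\infty$:
\[
U_m\approx\lim_\cU\sum_{j,k}t^{j+k}w_{jk},\qquad U_{m+1}\approx\lim_\cU\sum_{j,k}t^kw_{jk},\qquad a_{m+1}\approx\lim_\cU\sum_{j,k}w'_{jk}.
\]
Moreover,
\[
\sum_{j,k}w'_{jk}\le\sum_{j,k}(1-t^{j+k})w_{jk}+\sum_kt^kw'_{0k}+\frac1{1-t}\sum_{j,k}(t^k-t^{j+k})w_{jk}.
\]
The first sum on the right is $\frac12\E|\hat M(B)-\hat M(B_t)|^2\le C\lambda^{-1}\sqrt{1-t}$, where $C$ does not depend on $m$ by \eqref{e.Pibound}. The second tends to zero by \eqref{e.w0k}. Therefore
\[
a_{m+1}\le C\lambda^{-1}\sqrt{1-t}+\frac{U_{m+1}-U_m}{1-t}+o_{m\to\infty}(1).
\]
Averaging over $m$ and letting $t\to1$ proves the claim of Step 2.

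\emph{Step 5: conclusion.} Fix $\delta>0$. Let $F_m\le F$ be the maximum in \eqref{e.Ftheta} restricted to the $\pi$ with $|P_m^\perp M(\pi)P_m^\perp|\le\delta$. A Dirac mass at constant $y,y'$ satisfies this constraint. We have $F-F_m\le\lambda$ whenever $M^*$ satisfies the constraint, and $F-F_m\le C(1+\cut\cdot)$ always. Hence
\[
\bE F(x,W^{x_m})\le\bE F_m(W^{x_m})+\lambda+C\sqrt{a_m}/\delta.
\]
Since $\phi$ is a potential, \eqref{e.fields} gives
\[
|\phi(z,W+\Delta)-\phi(z,W)|^2\le\frac CN\sum_i|g_i(z,\Delta)|^2=\frac CN\sum_r\Delta\cdot\big(M(z)^{\otimes(r-1)}\otimes I\otimes M(z)^{\otimes(p-r)}\big)\Delta.
\]
A tensor $\Delta$ in the range of $\Pi_m^\perp$ is a sum of at most $2^p$ orthogonal pieces, each fixed by $P_m^\perp$ in two slots. For each piece and each $r$, keep the factor $M(z)$ in one such slot other than $r$, and bound the other factors by $I$. After integration against an admissible $\pi$, the right-hand side is at most $C\delta|\Delta|^2/N$.

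So $F_m$ is $C\sqrt{\delta/N}$-Lipschitz along the range of $\Pi_m^\perp$, with $C$ independent of $m$. Talagrand's inequality yields
\[
\E F_m(W^{x_m})\le\E F_m(W)+C\sqrt{\delta D_m}\le\E F(x,W)+C\sqrt{\delta D_0}.
\]
Choose $\lambda$ and $\delta$ small. Since the Ces\`aro means of $a_m\ge0$ vanish, the result follows.
\end{proof}

\section{Gaussian resampling of nested free energies}\label{s.resample}

\subsection{The defect of an ensemble}

The inequality in Proposition~\ref{p.onesided} can be strict, because $W$ may contain a hidden structure that the exploration does not find. We now measure the amount of such structure.

An observable $f$ on $\cA\times\cB$ is \emph{normalized over $\cA$} if
\[
\E_B\sum_{z\succ x}e^{Nf(z,W^x)}\le1\qquad\text{for all }N,x,W.
\]
By Jensen's inequality, the potential $f^\circ(z,W)$ is then normalized too. The \emph{defect} of an ensemble on $\cA$ is
\[
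\df(x,W)=\sup_\phi\bE F_\phi(x,W),
\]
where the supremum is over all alphabets $\cB$ and all potentials $\phi$ on $\cA\times\cB$ that are normalized over $\cA$. Taking $|\cB|=1$ and $\phi=0$ shows that $\df(x,W)\ge0$. The variational principle gives $\df(x,W)\le\lim_\cU\KL(W|x)/N<\infty$, and Jensen's inequality gives $\df(x,W^x)=0$.

\begin{lemma}\label{l.defect}
Let $(x,W)$ be an ensemble on $\cA$.
\begin{enumerate}
\item For every random refinement $z$ of $x$ and every potential $\phi$ normalized over $\cA$,
\[
\df(z,W)+\bE\phi(z,W)+\bH(z\,|\,x,W)\le\df(x,W).
\]
\item For every $\eta>0$, there is a random refinement $z$ of $x$ with $\df(z,W)\le\eta$.
\item The exploration satisfies $\df(x_m,W)\le\df(x,W)$. For every observable $f$ normalized over $\cA$,
\[
\bE f(x_m,W^{x_m})\le\bE k_m(x_m,W)+\df(x,W).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi$ be a potential normalized over the alphabet of $z$. Conditioning on $\Pi_zW^x$ shows that $\phi+\psi$ is normalized over $\cA$. By the variational principle,
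\[
\bE F_\psi(z,W)+\bE\phi(z,W)+\bH(z\,|\,x,W)\le\bE F_{\phi+\psi}(x,W)\le\df(x,W).
\]
This proves (1). For (2), choose $\phi$ within $\eta$ of the supremum, sample $z$ with probability proportional to $e^{N\phi(z,W)}$, and apply (1). For (3), apply (1) to $k_m$ and to $f^\circ$, and use \eqref{e.km}.
\end{proof}

The next lemma completes an arbitrary move $y$ into a coloring $z$. When $\df(x,W)$ is small, part (d) says that $W^z$ is hard to distinguish from $W^x$ once the new colors are forgotten. Part (e) says that the move keeps its entropy after resampling.

\begin{lemma}\label{l.plant}
Let $(xy,W)$ be an ensemble on $\cA\times\cB$, and let $\eta>0$. Put $\mathsf d=\df(x,W)$ and $s=\bH(y\,|\,x,W)$. There are a random refinement $z$ of $xy$ and a potential $\phi$ on its alphabet, normalized over $\cA$, such that:
\begin{enumerate}
\item[(a)] $\df(z,W)\le\eta$;
\item[(b)] $\bE f(z,W^z)\le\bE\phi(z,W)+2\eta$ for every observable $f$ normalized over $\cA$;
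\item[(c)] $\bE F_\phi(x,W^z)\le\mathsf d+\eta$ and $\bE F_\phi(xy,W^z)\le\mathsf d-s+\eta$;
\item[(d)] $\bE f(x,W^z)\le\bE\bar f(x,W)+\mathsf d+3\eta$ for every observable $f$ on $\cA$;
\item[(e)] $\bE f(xy,W^z)+s\le\bE F_f(x,W^z)+\mathsf d+3\eta$ for every observable $f$ on $\cA\times\cB$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $w\succ xy$ with $\df(w,W)\le\eta$. Among the potentials on the alphabet of $w$ that are normalized over $\cA$, choose $\phi_0$ maximizing $\bE\phi_0(w,W)$ up to $\eta$. The supremum is at most $\mathsf d$. Let $(w_m)$ be the exploration of $(w,W)$, and set
\[
z=w_m,\qquad\phi=\phi_0+k_m.
\]
Then (a) holds by Lemma~\ref{l.defect}(3).

By \eqref{e.km}, $F_\phi$ and $F_{\phi_0}$ agree at the levels of $x$ and of $xy$. In particular $\phi$ is normalized. Also,
\[
\bE F_{\phi_0}(xy,W)+s\le\bE F_{\phi_0}(x,W)\le\mathsf d.
\]
Viewed as observables of $(w,W)$, both free energies have the form \eqref{e.Ftheta}, the sum being over a second copy of the relevant colors. By Proposition~\ref{p.onesided}, we can choose $m$ so that (c) holds.

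For (b), let $f_0(w,W)=N^{-1}\log\E_B\sum_{z\succ w}e^{Nf(z,W^w)}$. This is a potential normalized over $\cA$, and $f-f_0$ is normalized over the alphabet of $w$. By Lemma~\ref{l.defect}(3) and the choice of $\phi_0$,
\[
\bE f(z,W^z)\le\bE f_0(w,W)+\bE k_m(z,W)+\eta\le\bE\phi(z,W)+2\eta.
\]
To get (d) and (e), apply (b) to the normalized observables
\[
f(x,\cdot)-\bar f(x,\cdot)+\phi-F_\phi(x,\cdot)\qquad\text{and}\qquad f(xy,\cdot)-F_f(x,\cdot)+\phi-F_\phi(xy,\cdot),
\]
and use (c). Potentials take the same value at $W^z$ and at $W$.
\end{proof}

\subsection{Induction on the number of moves}

\begin{definition}
A bounded observable $\Phi$ is \emph{stable} if for every $\eps>0$ there is $M\ge1$ such that
\begin{equation}\label{e.stable}
|\bE\Phi(z,W)-\bE\Phi(z,W^z)|\le\eps+M\df(z,W)
\end{equation}
for every ensemble $(z,W)$ whose alphabet has that of $\Phi$ as a factor. The constant $M$ may not depend on the ensemble or on its alphabet.
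\end{definition}

For a bounded observable $\Phi$ on $\cA\times\cB$ and a temperature $T\ge0$, define
\begin{equation}\label{e.Psi}
\Psi(x,W)=\max_\pi\Big\{\int\Phi(xy,W)\,\d\pi(y)+\frac TN\Ent(\pi)\Big\}.
\end{equation}
This is $TF_{\Phi/T}(x,W)$ if $T>0$, and $\max_y\Phi(xy,W)$ if $T=0$.

\begin{proposition}\label{p.stable}
If $\Phi$ is stable, then so is $\Psi$. Consequently, all the $\Phi_k$ in \eqref{e.game} are stable.
\end{proposition}

\begin{proof}
Bounded potentials are stable, and stability is preserved by a change of sign. So the second assertion follows from the first.

Let $L$ be a Lipschitz constant of $\Phi$ for $\cut\cdot$. It is also one for $\Psi$. Fix $\eps>0$, let $M$ be as in \eqref{e.stable} for $\Phi$, and fix $\zeta\in(0,1/M]$ and $\eta>0$. Let $(x,W)$ be an ensemble on any alphabet having that of $\Psi$ as a factor. We rename this alphabet $\cA$, and put $\mathsf d=\df(x,W)$. Below, $C$ depends only on $p$, $L$, $T$ and $\sup|\Phi|$.

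\emph{Upper bound.} Sample $y$ from a maximizer in \eqref{e.Psi}, and let $s$ and $z$ be as in Lemma~\ref{l.plant}. By stability and (a),
\begin{equation}\label{e.move}
\bE\Psi(x,W)=\bE\Phi(z,W)+Ts\le\bE\Phi(z,W^z)+Ts+\eps+M\eta.
\end{equation}
We have $\bE\Phi(z,W^z)+Ts\le\bE\Psi(x,W^z)+T(\mathsf d+3\eta)$. This is trivial if $T=0$, and it is (e) for $\Phi/T$ otherwise. By (d) for $\zeta\Psi$ and \eqref{e.conc},
\[
\bE\Psi(x,W^z)\le\bE\Psi(x,W^x)+\zeta L^2/2+(\mathsf d+3\eta)/\zeta.
\]
Letting $\eta\to0$, we obtain
\begin{equation}\label{e.upper}
\bE\Psi(x,W)\le\bE\Psi(x,W^x)+\eps+C\zeta+(T+1/\zeta)\,\mathsf d.
\end{equation}

\emph{Lower bound.} Apply the same construction to the ensemble $(x,W')$, where $W'=W^x$. Its defect is zero. We get $y'$, $s'$, $z'$, and a potential $\phi$ on the alphabet $\cC$ of $z'$. Write $W''=(W')^{z'}$, and form the potential $\Phi^\circ$ on $\cC$. By \eqref{e.move},
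\begin{equation}\label{e.v}
\bE\Psi(x,W^x)\le v+\eps+M\eta,\qquad\text{where }v=\bE\Phi^\circ(z',W')+Ts'.
\end{equation}
We use a smoothed version of $\phi$ to choose a move for the original tensor $W$. Fix $r\in(0,1)$, and set $\rho=\sqrt{(1-r)/(1+r)}$ and $\theta=\zeta T$. Define the potentials
\[
\mathsf n(z,W)=\cut{(\Pi_z-\Pi_x)W},\qquad\psi=\phi+\zeta\Phi^\circ-2r\zeta L\,\mathsf n,\qquad\tilde\psi=\frac1N\log\sQ_\rho e^{N\psi},
\]
and the free energies $X=F^\theta_\psi$ and $\tilde X=F^\theta_{\tilde\psi}$.

\emph{Step 1.} We show that
\begin{equation}\label{e.step1}
\bE X(x,W'')\ge\zeta v-C(\zeta r+\zeta^2+\eta).
\end{equation}
The observable $f=\psi-\frac\theta{1+\theta}F_\psi(xy,\cdot)-\frac1{1+\theta}X$ satisfies $\sum_{z\succ x}e^{Nf}=1$. So (b) gives
\[
\bE X(x,W'')\ge(1+\theta)\big(\bE(\psi-\phi)(z',W')-2\eta\big)-\theta\,\bE F_\psi(xy',W'').
\]
Since $(\Pi_{z'}-\Pi_x)W'=(\Pi_{z'}-\Pi_x)B$, \eqref{e.Pibound} gives $\bE\,\mathsf n(z',W')\le C$. Since $\psi\le\phi+C\zeta$, (c) gives $\bE F_\psi(xy',W'')\le-s'+\eta+C\zeta$. This proves \eqref{e.step1}.

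\emph{Step 2.} We show that
\begin{equation}\label{e.step2}
\bE\tilde X(x,W)\ge\bE X(x,W'')-(\mathsf d+4\eta)/r.
\end{equation}
Let $(x_m)$ be the exploration of $(x,W)$. By Proposition~\ref{p.onesided}, there is $m$ with $\bE\tilde X(x,W)\ge\bE\tilde X(x,W^{x_m})-\eta$. Lemma~\ref{l.defect}(3), applied to $k_m-r\tilde X-\overline{(-r\tilde X)}(x,\cdot)$, gives
\[
r\,\bE\tilde X(x,W^{x_m})\ge-\bE\,\overline{(-r\tilde X)}(x,W)-\mathsf d.
\]
The quantity $e^{NX}$ is a concave function of the weights $(e^{N\psi(z,\cdot)})_{z\succ x}$. Hence $e^{N\tilde X}\ge\sQ_\rho e^{NX}$, and reverse hypercontractivity gives $-\overline{(-r\tilde X)}\ge\overline{rX}$. Finally, (d) gives
\[
\bE\,\overline{rX}(x,W)=\bE\,\overline{rX}(x,W')\ge r\,\bE X(x,W'')-3\eta.
\]
Together these inequalities prove \eqref{e.step2}.

\emph{Step 3.} We show that
\begin{equation}\label{e.step3}
\bE\tilde X(x,W)\le\zeta\,\bE\Psi(x,W)+\zeta\eps+\mathsf d+C\zeta\sqrt r.
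\end{equation}
We have $|\Phi^\circ(z,W_1)-\Phi^\circ(z,W_2)|\le L\cut{\Pi_z(W_1-W_2)}$ and $1-\rho\le1-\rho^2\le2r$. So the substitution that defines $\sQ_\rho$ lowers $\Phi^\circ$ by at most $2rL\,\mathsf n+C\sqrt r\cut B$. By Gaussian concentration of $\cut B$,
\[
e^{N\psi}\,\sQ_\rho e^{-N\zeta\Phi^\circ}\le e^{N\phi+NC\zeta\sqrt r}.
\]
The operator $\sQ_\rho$ is self-adjoint under the law of a resampled tensor. It follows that the potential $\tilde\psi-\zeta\Phi^\circ-C\zeta\sqrt r$ is normalized over $\cA$.

Now sample $z$ from the maximizer in \eqref{e.Ftheta} for $\tilde X(x,W)$, and let $y$ be its $\cB$-component. By Lemma~\ref{l.defect}(1),
\begin{align*}
\bE\tilde X(x,W)&=\bE\tilde\psi(z,W)+\bH(z\,|\,x,W)+\zeta T\,\bH(y\,|\,x,W)\\
&\le\zeta\,\bE\Phi^\circ(z,W)-\df(z,W)+\zeta T\,\bH(y\,|\,x,W)+\mathsf d+C\zeta\sqrt r.
\end{align*}
Since $\zeta M\le1$, stability bounds the first two terms by $\zeta(\bE\Phi(z,W)+\eps)$. The definition of $\Psi$ then gives \eqref{e.step3}.

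We combine \eqref{e.v}--\eqref{e.step3} and let $\eta\to0$:
\[
\bE\Psi(x,W)\ge\bE\Psi(x,W^x)-2\eps-C(\sqrt r+\zeta)-\frac{2\,\mathsf d}{r\zeta}.
\]
The parameters $\eps,r,\zeta$ can be taken arbitrarily small, independently of the ensemble. With \eqref{e.upper}, this shows that $\Psi$ is stable.
\end{proof}

\section{Planted models and the Hamilton--Jacobi equation}\label{s.hj}

Throughout this section, $\nu$ is a type on $\cC=\cA\times\cB$, and we use the notation of Section~\ref{ss.setting}.

\subsection{The planted model of a type}

Fix class sizes $N_c$ with $N_c/N\to n_c$, and $N_c=0$ if $n_c=0$. Let $z=z^\nu$ be uniform among the colorings with these class sizes, and let $x$ be its $\cA$-component. For $c\in\cC_+$, put $v_c=1_c/\sqrt{N_c}$. Define a linear map $\Gamma_z$ from tensors to $(\R^N)^\cE$ through its adjoint,
\[
\Gamma_z^*a=\sum_{(r,\alpha)\in\cE}(P_z^\perp a^{r,\alpha})\otimes_rv_\alpha .
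\]
Then $\Gamma_z\Gamma_z^*=P_z^\perp$ on each component, and $\Gamma_z^*\Gamma_z=\Pi_z-P_z^{\otimes p}$. The array $\Gamma_zW$ consists of the local fields, normalized and centered within each class.

Given $z$, let $\hat g\in(\R^N)^\cE$ have independent rows $\hat g_i\sim\Law(\hat{\mathsf g}\,|\,\mathsf c=z_i)$. The \emph{planted model} is
\[
W^\nu=B-\Gamma_z^*\Gamma_zB+\Gamma_z^*\hat g+S_z,\qquad S_z=\sqrt N\sum_{\gamma\in\cC_+^p}\hat b_\gamma\,v_{\gamma_1}\otimes\dots\otimes v_{\gamma_p}.
\]
Given $z$, the tensor $(W^\nu)^z$ has the law of $W^\nu$. By the law of large numbers, $\E\,d(\tp(z,W^\nu),\nu)\to0$. Also, $\|W^\nu\|_*$ is bounded in $L^2$, and is at most some constant with probability tending to one. The tensor $W^\nu$ is the image of $(B+S_z,\hat g)$ under a linear map that sends the standard Gaussian law to the standard Gaussian law. Hence
\begin{equation}\label{e.KLupper}
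\KL(W^\nu|z)\le NJ(\nu)+o(N).
\end{equation}

\begin{lemma}\label{l.type}
Let $f$ be an observable on $\cC$, and let $R,\eps>0$. There is a neighborhood of $\nu$ such that, for all large $N$ and all $(z,W)$ with $\|W\|_*\le R$ and type in this neighborhood,
\[
|f^\circ(z,W)-\E f(z^\nu,W^\nu)|\le\eps.
\]
\end{lemma}

\begin{proof}
It suffices to consider a sequence $(z,W)$ with $N\to\infty$, $\|W\|_*\le R$ and $\tp(z,W)\to\nu$. By Hamming continuity, we may change $o(N)$ colors so that $z$ has class sizes $N_c$. In each class, the empirical laws of the fields of $(z,W)$ and of $(z^\nu,W^\nu)$ have the same limit in the $1$-Wasserstein distance. After a permutation of the sites, we therefore have $z^\nu=z$ and $N^{-1}\sum_i\E|g_i(z,W-W^\nu)|\to0$. Since $f^\circ$ is a potential, \eqref{e.fields} gives $\E|f^\circ(z,W)-f^\circ(z^\nu,W^\nu)|\to0$. Finally, $\E f^\circ(z^\nu,W^\nu)=\E f(z^\nu,W^\nu)$.
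\end{proof}

\begin{lemma}\label{l.test}
For every real $j<J(\nu)$, there is $\lambda$ such that the potential $\phi=j-\lambda\,d(\tp(z,W),\nu)$ satisfies, for all large $N$ and all colorings $z$ and $x$,
\[
\E e^{N\phi(z,B)}\le1,\qquad\E e^{NF_\phi(x,B)}\le e^{N\Ent(\mathsf c|\mathsf a)}.
\]
\end{lemma}

\begin{proof}
Let $j<j'<J(\nu)$. If $\tp(z,B)$ is close to $\nu$, then two events occur. The numbers $N^{-1/2}B\cdot v_{\gamma_1}\otimes\dots\otimes v_{\gamma_p}$ are close to $\hat b_\gamma$, and the empirical law of the rows of $\Gamma_zB$ in each class $c\in\cC_+$ is close to $\Law(\hat{\mathsf g}\,|\,\mathsf c=c)$. These events are independent.

The array $\Gamma_zB$ has the law of an i.i.d.\ standard Gaussian array minus its class means. The class means are independent of the centered array and tend to zero in probability. So Sanov's theorem \cite[Theorem~6.2.10]{DZ} and the Gaussian tail bound give, for small $\delta$, large $N$ and all $z$,
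\[
\P\big(d(\tp(z,B),\nu)<\delta\big)\le e^{-Nj'}.
\]
This probability vanishes unless the color frequencies of $z$ are within $\delta$ of those of $\nu$. If $\delta$ is small, at most $e^{N(\Ent(\mathsf c|\mathsf a)+(j'-j)/2)}$ refinements of a given $x$ have this property. Any $\lambda$ with $\lambda\delta>|j|+\log|\cC|$ now works.
\end{proof}

\subsection{A selection principle}

For $\kappa<1$, let $\cD_\kappa=\{(t,h)\in\cD:tI+h_\cE\preceq\kappa I\}$. Let $\mathcal K=\{q\succeq0:q_\cC\preceq I\}$.

\begin{definition}\label{d.sol}
A \emph{solution} of \eqref{e.hj} is a function $u:\cD\to\R$ that is Lipschitz and semi-convex on each $\cD_\kappa$, has the prescribed initial value, satisfies $\nabla_hu\in\mathcal K$ almost everywhere, and is a viscosity solution in the interior of $\cD$.
\end{definition}

For a semi-convex function, the viscosity property amounts to two conditions at interior points. The equation holds wherever $u$ is differentiable, and $\ell\ge\sH(q)$ for every $(\ell,q)$ in the subdifferential $\partial u$. We recall that $\partial u$ is compact and convex, and that its extreme points are limits of gradients \cite[Theorem~25.6]{Roc}.

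If $q,A\succeq0$, then $(q+sA)^{\otimes p}$ is a polynomial in $s$ with positive semi-definite coefficients. Hence $s\mapsto\sH(q+sA)$ is nondecreasing and convex on $[0,\infty)$. Each term of $\Theta$ has at most one factor in $\R^\cE$. So if moreover $A$ is supported on the $\cE$-block and $q_\cC\preceq aI$, then
\begin{equation}\label{e.Hblock}
\sH(q+A)\le\sH(q)+a^{p-1}\tr A.
\end{equation}

\begin{lemma}\label{l.unique}
Equation \eqref{e.hj} has at most one solution.
\end{lemma}

\begin{proof}
Let $u,u'$ be solutions, and suppose that $u'>u$ at an interior point of some $\cD_\kappa$. The difference $u'-u$ is bounded on $\cD_\kappa$, since it is Lipschitz and vanishes at $t=0$. For small $\eps,\eta,\eta'>0$, the function
\[
u'-u-\eps t+\eta\log\det\big((\kappa-t)I-h_\cE\big)+\eta'(\log\det h-\tr h)
\]
has a positive maximum. All the added terms are nonpositive, so the maximum is attained at an interior point. At this point, let $A=\eta((\kappa-t)I-h_\cE)^{-1}$, extended by zero outside the $\cE$-block. Since the maximum is positive, $A$ stays bounded as $\eta'\to0$.

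Let $(\sH(q'),q')$ be a limit of gradients of $u'$ at this point. It belongs to $\partial u'$. By maximality, $(\sH(q')-\eps-\tr A,\,q)\in\partial u$, where $q=q'-A+\eta'h^{-1}-\eta'I$. Thus $q\in\mathcal K$, $q$ is bounded, and $0\preceq q'\preceq q+\eta'I+A$. By \eqref{e.Hblock},
\[
\sH(q)+\eps+\tr A\le\sH(q')\le\sH(q+\eta'I)+(1+\eta')^{p-1}\tr A.
\]
Letting $\eta'\to0$ gives a contradiction.
\end{proof}

Let $\mathcal P$ be the self-dual cone of pairs $(t,h)$ with $t\ge0$ and $h\succeq0$. We say that $u$ has \emph{increasing differences} if, whenever the four points are in its domain,
\begin{equation}\label{e.incr}
u(w+a+b)+u(w)\ge u(w+a)+u(w+b)\qquad\text{for }a,b\in\mathcal P.
\end{equation}

\begin{lemma}[Selection principle]\label{l.select}
Let $u$ be locally semi-convex with increasing differences in the interior of $\cD$. Assume that $\nabla_hu\succeq0$ and $\partial_tu=\sH(\nabla_hu)$ wherever $u$ is differentiable. Then $u$ is a viscosity solution in the interior of $\cD$.
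\end{lemma}

\begin{proof}
Directional derivatives inherit \eqref{e.incr}. The support function of $\partial u(w)$ is the directional derivative of $u$ at $w$. The support function of an exposed face of a compact convex set is a directional derivative of the support function of that set. So if $K$ is obtained from $\partial u(w)$ by repeatedly passing to exposed faces, its support function $\varsigma$ satisfies \eqref{e.incr} everywhere.

We show by induction on the dimension of such a $K$ that $\ell-\sH(q)\ge0$ on $K$. This function vanishes at the extreme points of $K$, since they are extreme in $\partial u(w)$. This settles dimension zero.

By \eqref{e.incr} at the origin and subadditivity, $\varsigma$ is additive on $\mathcal P$. It is therefore linear on $\mathcal P$, and its gradient $k^*$ in the interior of $\mathcal P$ is an exposed point of $K$. For $k\in K$ and $a\in\mathcal P$ we have $k\cdot a\le k^*\cdot a$, so $k^*-k\in\mathcal P$. Every point of $K$ lies on a segment from $k^*$ to a point $k'$ of the relative boundary, and $k'$ belongs to an exposed face of lower dimension. The function $\ell-\sH(q)$ is nonnegative at both ends. It is concave on the segment because $k^*-k'\in\mathcal P$. This completes the induction.
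\end{proof}

\subsection{The relative entropy of a planted model}

\begin{proposition}\label{p.hj}
Equation \eqref{e.hj} has a unique solution. If $J(\nu)<\infty$, then
\[
\lim_{N\to\infty}\frac1N\KL(W^\nu|x)=\sR_\cA(\nu),\qquad\lim_{N\to\infty}\frac1N\KL(W^\nu|z)=J(\nu).
\]
\end{proposition}

\begin{proof}
In Steps 1--4 we assume that $\hat{\mathsf g}$ is bounded.

\emph{Step 1: an enriched model.} We observe $O=(W,Y)$, where $W$ is a tensor and $Y$ has $N$ rows in $\R^\cE\oplus\R^{\cC_+}$. For $(t,h)\in\cD$, let $\Sigma$ be the covariance equal to $tI$ on $W$ and to $h$ on each row of $Y$. Set
\[
\cL(W,Y)=\Gamma_zW+Y^\cE,\qquad s=\Big(S_z,\big(0,\sqrt{N/N_{z_i}}\,e_{z_i}\big)_{i}\Big),\qquad\mathsf D=I-\cL\Sigma\cL^*,
\]
where $Y^\cE$ consists of the $\cE$-columns of $Y$. On $\cD_\kappa$ we have $(1-\kappa)I\preceq\mathsf D\preceq I$. Given $(z,\hat g)$, let
\begin{equation}\label{e.O}
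O\sim\mathcal N\big(\Sigma(s+\cL^*\hat g),\ \Sigma-\Sigma\cL^*\cL\Sigma\big).
\end{equation}
This is the law of $\Sigma s+O'$, where $O'\sim\mathcal N(0,\Sigma)$ is conditioned on $\cL O'+\mathcal N(0,\mathsf D)=\hat g$. Writing $\varphi_{\mathsf D}$ for the density of $\mathcal N(0,\mathsf D)$, the density of \eqref{e.O} with respect to $\mathcal N(0,\Sigma)$ is thus
\[
\Lambda(\Sigma,o)=e^{s\cdot o-\frac12s\cdot\Sigma s}\,\frac{\varphi_{\mathsf D}(\hat g-\cL(o-\Sigma s))}{\varphi_I(\hat g)}.
\]
Let $Z(\Sigma,o)$ be the average of $\Lambda$ over $(z,\hat g)$ given $x$. Let $\langle\cdot\rangle$ be the posterior average over $(z,\hat g)$ given $(x,O)$. Define
\[
u_N(t,h)=\frac2N\E\log Z(\Sigma,O)=\frac2N\E\KL\big(\Law(O|x)\,\|\,\mathcal N(0,\Sigma)\big).
\]

\emph{Step 2: derivatives.} Put $a=\mathsf D^{-1}(\hat g-\cL(o-\Sigma s))$, so that $\nabla_o\log\Lambda=s+\cL^*a$. Then
\[
U:=\nabla_o\log Z=\langle s+\cL^*a\rangle,\qquad\mathsf M:=\nabla_o^2\log Z=\mathsf M^+-\mathsf M^-,
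\]
where $\mathsf M^+$ is the posterior covariance of $s+\cL^*a$ and $\mathsf M^-=\langle\cL^*\mathsf D^{-1}\cL\rangle$. Under \eqref{e.O}, we have $a=\hat g+\mathcal N(0,\mathsf D^{-1}-I)$. A posterior sample has the same joint law with $(x,O)$ as the true $(z,\hat g)$. Since $\hat{\mathsf g}$ is centered in each class, it follows that on $\cD_\kappa$,
\begin{equation}\label{e.bounds}
\E|U|^2+\E\tr\mathsf M^+\le CN,\qquad0\preceq\mathsf M^-\preceq CI,\qquad\tr\mathsf M^-\le CN,\qquad\E\langle|P_za|^2\rangle\le C.
\end{equation}
Here $C$ depends on $\hat{\mathsf g}$ only through a bound on its second moment.

Gaussian convolution shows that $\Lambda(\Sigma,o)=\E\Lambda(\Sigma+\Sigma',o+\mathcal N(0,\Sigma'))$. So along a ray $\Sigma+\tau\dot\Sigma$ with $\dot\Sigma\succeq0$, the function $Z$ evaluated along a Brownian motion is a positive martingale. Tilting by it gives a process whose marginals are the laws of $O$. By the formulas of It\^o and Girsanov, for a standard Brownian motion $\mathsf B$,
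\begin{equation}\label{e.ito}
\d\log Z=\tfrac12U\cdot\dot\Sigma U\,\d\tau+U\cdot\dot\Sigma^{1/2}\d\mathsf B,\qquad\d U=\mathsf M\dot\Sigma^{1/2}\d\mathsf B.
\end{equation}
All derivatives of $\log Z$ grow polynomially, so $u_N$ is smooth in the interior. From \eqref{e.ito} and linearity, for all directions $\dot\Sigma,\dot\Sigma'$ corresponding to variations of $(t,h)$,
\begin{equation}\label{e.deriv}
\partial_{\dot\Sigma}u_N=\frac1N\E[U\cdot\dot\Sigma U],\qquad\partial_{\dot\Sigma}\partial_{\dot\Sigma'}u_N=\frac1N\E\tr(\dot\Sigma\mathsf M\dot\Sigma'\mathsf M).
\end{equation}

By \eqref{e.bounds}, the $u_N$ are uniformly Lipschitz on $\cD_\kappa$. They have increasing differences, because the last trace is nonnegative when $\dot\Sigma,\dot\Sigma'\succeq0$. They are uniformly semi-convex on $\cD_\kappa$, because $\tr(\dot\Sigma\mathsf M^+\dot\Sigma\mathsf M^+)\ge0$ for every symmetric $\dot\Sigma$, and the terms containing $\mathsf M^-$ have mean $O(N)$.

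Let $\mathsf X$ be the matrix with rows $(a_i,\sqrt{N/N_{z_i}}\,e_{z_i})$. Let $\mathsf X'$ be an independent posterior copy, and put
\[
\mathsf r=\mathsf X^\intercal\mathsf X'/N,\qquad\hat q=\langle\mathsf r\rangle=\langle\mathsf X\rangle^\intercal\langle\mathsf X\rangle/N.
\]
The $Y$-component of $s+\cL^*a$ is $\mathsf X$. Its $W$-component is $S_z+\Gamma_z^*a$, which differs from $N^{-(p-1)/2}\mathsf X^{\otimes p}\Theta$ by at most $C|P_za|$ in norm. Therefore
\begin{equation}\label{e.grad}
\nabla_hu_N=\E\hat q\in\mathcal K,\qquad\partial_tu_N=\E\langle\sH(\mathsf r)\rangle+o(1).
\end{equation}

\emph{Step 3: $\Var\log Z=O(N)$, locally uniformly in $(t,h)$.} By symmetry, we may fix the true coloring $z$. Then $O$ is the sum of $\Sigma(s+\cL^*\hat g)$ and an independent Gaussian vector with bounded covariance. By the Poincar\'e inequality, the Gaussian vector contributes at most $C\E|U|^2$ to the variance. Since $\mathsf M\succeq-CI$, resampling the bounded row $\hat g_i$ lowers $\log Z$ by at most $C(1+|(\cL\Sigma U)_i|)$. The one-sided Efron--Stein inequality bounds the contribution of the rows by $C(N+\E|U|^2)$. We conclude with \eqref{e.bounds}.

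\emph{Step 4: identification of the limit.} Let $u$ be a locally uniform limit of $u_N$ along a subsequence, and let $(t,h)$ be an interior point where $u$ is differentiable. By semi-convexity \cite[Theorem~24.5]{Roc}, the gradients of $u_N$ at any points tending to $(t,h)$ converge to $\nabla u(t,h)$.

The first derivative of $\tau\mapsto u_N(t,h+\tau I)$ is bounded. So its second derivative is at most $C\sqrt N$ at some $\tau_N\in[0,N^{-1/2}]$. We work at $h_N=h+\tau_NI$. By \eqref{e.deriv} and \eqref{e.bounds}, the posterior covariance of $\mathsf X$ satisfies $\E|\Cov\mathsf X|^2\le CN^{3/2}$. Hence
\[
\E\langle|\mathsf r-\hat q|^2\rangle\le\frac C{N^2}\E\big[|\Cov\mathsf X|^2+|\langle\mathsf X\rangle|^2\,|\Cov\mathsf X|\big]\to0.
\]

Next, fix $A\succeq0$ and run \eqref{e.ito} along $h_N+\tau A$ for $\tau\in[0,\eps]$. The process $\langle\mathsf X\rangle_\tau$ is a martingale, so
\[
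\frac1N\E|\langle\mathsf X\rangle_\eps-\langle\mathsf X\rangle_0|^2=\tr\nabla_hu_N(t,h_N+\eps A)-\tr\nabla_hu_N(t,h_N).
\]
This vanishes as $N\to\infty$ and then $\eps\to0$. By \eqref{e.ito}, the same is true of
\[
\E\Big|A\cdot\hat q_0-\frac2{N\eps}(\log Z_\eps-\log Z_0)\Big|.
\]
With Step 3, we get $\E|A\cdot(\hat q_0-\E\hat q_0)|\to0$. Thus $\mathsf r$ converges in probability to $\nabla_hu(t,h)$. Its moments are bounded, so \eqref{e.grad} gives $\partial_tu=\sH(\nabla_hu)$ at $(t,h)$. By Lemma~\ref{l.select}, $u$ is a viscosity solution.

At $t=0$, the rows of $Y$ are independent given $z$. Let $Z'$ be defined like $Z$, but with the colors $z_i$ drawn independently given $x$, with probabilities proportional to the $N_c$. The prescribed class sizes then have probability at least $N^{-C}$, so $Z\le N^CZ'$. Hence $0\le\E\log(Z/Z')\le C\log N$. Since $Z'$ factorizes over the sites, $u(0,\cdot)$ is the initial value in \eqref{e.hj}. By Lemma~\ref{l.unique}, the whole sequence $u_N$ converges to the unique solution.

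\emph{Step 5: unbounded fields.} For general $\hat{\mathsf g}$, choose a bounded $\hat{\mathsf g}'$, centered in each class, with $\E|\hat{\mathsf g}-\hat{\mathsf g}'|^2\le\delta^2\le1$. The polynomial $\sH$ does not change. Denote the corresponding objects with primes, and couple the observations so that $O-O'=\Sigma\cL^*(\hat g-\hat g')$. On the range of $\Sigma$, the bounds $\E|U|^2\le CN$ and $\mathsf M\succeq-CI$ hold in both models. Nonnegativity of relative entropy and semi-convexity give
\[
\E\log Z(O)\ge\E\log Z'(O)\ge\E\log Z'(O')-CN\delta,
\]
and likewise with the roles exchanged. So $|u_N-u_N'|\le C\delta$ locally uniformly in $\cD$. The same argument on one site compares the initial values. The Lipschitz and semi-convexity constants of $u'$ are uniform in $\delta$, and viscosity solutions are stable under locally uniform limits. Hence $u_N$ converges to the unique solution of \eqref{e.hj} in general.

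\emph{Step 6: the limit $t\to1$.} Assume $J(\nu)<\infty$. Let $W_t=\sqrt t\,W^\nu+\sqrt{1-t}\,B$, with a new independent $B$. By \eqref{e.O}, $u_N(t,0)=\frac2N\KL(W_t|x)$. The difference $\KL(W_t|z)-\KL(W_t|x)$ is the mutual information of $z$ and $W_t$ given $x$. Applying the data processing inequality twice,
\begin{equation}\label{e.dp}
0\le\KL(W^\nu|x)-\KL(W_t|x)\le\KL(W^\nu|z)-\KL(W_t|z).
\end{equation}
With $\phi$ as in Lemma~\ref{l.test}, the variational principle gives
\[
\frac1N\KL(W_t|z)\ge\E\phi(z,W_t)\ge j-C\lambda\sqrt{1-t}-o(1).
\]
At $t=1$, this and \eqref{e.KLupper} show that $\KL(W^\nu|z)/N\to J(\nu)$. They also show that the right-hand side of \eqref{e.dp}, divided by $N$, vanishes as $N\to\infty$ and then $t\to1$. This completes the proof.
\end{proof}

\section{Proof of the main results}\label{s.proof}

\subsection{Preliminaries}

For a type $\nu$ and an observable $f$, write $\nu[f]=\bE f(z^\nu,W^\nu)$. This number may depend on $\cU$, whereas $\sK$ and $\sS$ do not.

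\begin{lemma}\label{l.dual}
Let $\nu$ be a type on $\cC=\cA\times\cB\times\cB'$ whose marginal $\mu$ on $\cA$ has finite cost. Write $z^\nu=xyy'$. If $J(\nu)<\infty$, then $\sS(\nu)=\lim_N\Ent(y\,|\,x,W^\nu)/N$, and
\begin{align}
\sK(\nu)&=\sup\{\nu[f]:f\text{ observable on }\cA,\ \bar f\le0\},\label{e.dualK}\\
-\sS(\nu)&=\sup\{\nu[f']:f'\text{ observable on }\cA\times\cB,\ F_{f'}(x,\cdot)\le0\}.\label{e.dualS}
\end{align}
If $J(\nu)=\infty$, the supremum in \eqref{e.dualK} is infinite.
\end{lemma}

\begin{proof}
The first assertion follows from Proposition~\ref{p.hj} and the identity
\begin{equation}\label{e.entid}
\Ent(y\,|\,x,W)=\Ent(y\,|\,x)+\KL(W|x)-\KL(W|xy).
\end{equation}

Let $\sR'(\nu)$ be the supremum of $\nu[f]$ over the observables $f$ on $\cA$ with $\E e^{Nf(x,B)}\le1$ for all $x$ and all large $N$. Let $\phi$ be as in Lemma~\ref{l.test}. Then $F_\phi(x,\cdot)-\Ent(\mathsf c|\mathsf a)$ is such an observable, and $\nu[F_\phi(x,\cdot)]\ge j$. So $\sR'(\nu)=\infty$ if $J(\nu)=\infty$. If $J(\nu)<\infty$, the variational principle gives $\sR'(\nu)\le\sR_\cA(\nu)$. Together with \eqref{e.entid} for the pair $yy'$, it also gives
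\begin{equation}\label{e.Fphi}
\nu[F_\phi(x,\cdot)]\ge j+\Ent(\mathsf c|\mathsf a)+\sR_\cA(\nu)-J(\nu).
\end{equation}
Letting $j\uparrow J(\nu)$, we get $\sR'(\nu)=\sR_\cA(\nu)$. In particular $\sR'(\mu)=J(\mu)$.

By Lemma~\ref{l.type} applied to $\mu$, we have $\nu[f]=\mu[f]$ for every potential $f$ on $\cA$. Let $\sK'$ be the supremum in \eqref{e.dualK}. The decomposition $f=(f-\bar f)+\bar f$ gives $\sR'(\nu)\le\sK'+\sR'(\mu)$. Conversely, if $\bar f_1\le0$ and $f_2$ is admissible for $\sR'$, then $f_1+f_2^\circ$ is admissible for $\sR'$, and $\nu[f_2^\circ]=\mu[f_2]$. Hence $\sR'(\nu)=\sK'+J(\mu)$. This proves \eqref{e.dualK} and the last assertion.

In \eqref{e.dualS}, the variational principle gives $\nu[f']+\sS(\nu)\le0$. For the converse, take $f'=F_\phi(xy,\cdot)-F_\phi(x,\cdot)$. Use \eqref{e.Fphi} with $\cA\times\cB$ in place of $\cA$, and the bound $\nu[F_\phi(x,\cdot)]\le\Ent(\mathsf c|\mathsf a)+\sR_\cA(\nu)$. They give $\nu[f']\ge j-J(\nu)-\sS(\nu)$.
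\end{proof}

\begin{proposition}\label{p.onemove}
Let $\Phi$ be a stable observable on $\cA\times\cB$ that is $L$-Lipschitz for $\cut\cdot$, and define $\Psi$ by \eqref{e.Psi}. For every type $\mu$ of finite cost on $\cA$,
\[
\mu[\Psi]=\sup_\nu\big\{\nu[\Phi]+T\sS(\nu)-L\sqrt{2\sK(\nu)}\big\},
\]
where $\nu$ ranges over the extensions of $\mu$ by $\cB$.
\end{proposition}

\begin{proof}
Let $\nu$ be an extension. Using the conditional law of the planted $y$ in \eqref{e.Psi} gives $\nu[\Phi]+T\sS(\nu)\le\nu[\Psi]$. By \eqref{e.conc}, the observable $\zeta(\Psi-\Psi^\circ)-\zeta^2L^2/2$ on $\cA$ is admissible in \eqref{e.dualK}. Since $\nu[\Psi^\circ]=\mu[\Psi]$, optimizing over $\zeta>0$ gives $\nu[\Psi]\le\mu[\Psi]+L\sqrt{2\sK(\nu)}$. So $\mu[\Psi]$ is at least the supremum.

For the converse, fix $\zeta>0$ and a real number
\[
\Xi>\sup_\nu\{\nu[\Phi]+T\sS(\nu)-\sK(\nu)/\zeta\}.
\]
Since $-\sK/\zeta\le-L\sqrt{2\sK}+\zeta L^2/2$, it suffices to prove $\mu[\Psi]\le\Xi$.

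Let $(x,W)$ be the planted model of $\mu$. It is an ensemble with zero defect. Sample $y$ from a maximizer in \eqref{e.Psi}, and let $s$ and $z$ be as in Lemma~\ref{l.plant}. Choose $R$ such that $\|W\|_*\le R$ with probability tending to one. Consider the closure of the set of types, on the alphabet of $z$, of tensors of norm at most $R$. Let $\mathcal T$ be its compact subset of types with marginal $\mu$.

By Lemma~\ref{l.dual}, for each $\nu\in\mathcal T$, of finite cost or not, there are $f_\nu$ and $f'_\nu$, admissible in \eqref{e.dualK} and \eqref{e.dualS}, such that
\[
\nu[\Phi-Tf'_\nu-f_\nu/\zeta]<\Xi.
\]
By Lemma~\ref{l.type}, there is an open neighborhood of $\nu$ on which $(\Phi-Tf'_\nu-f_\nu/\zeta)^\circ(z,\cdot)\le\Xi$, for tensors of norm at most $R$ and for a set of $N$ in $\cU$. Finitely many of these neighborhoods cover $\mathcal T$, say those of $\nu_1,\dots,\nu_m$. Since $\tp(x,W)\to\mu$, compactness shows that their union contains $\tp(z,W)$ with probability tending to one. Set
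\[
f=\max(0,f_{\nu_1},\dots,f_{\nu_m}),\qquad f'=\max(-\log|\cB|,f'_{\nu_1},\dots,f'_{\nu_m}).
\]
The observable $\Phi-Tf'-f/\zeta$ is bounded above, so we get
\[
\bE(\Phi-Tf'-f/\zeta)(z,W^z)\le\Xi.
\]
Both $\bar f$ and $F_{f'}(x,\cdot)$ are at most $N^{-1}\log(m+1)$. Parts (d) and (e) of Lemma~\ref{l.plant} therefore give $\bE f(x,W^z)\le3\eta$ and $\bE f'(xy,W^z)\le-s+3\eta$. With \eqref{e.move}, we obtain
\[
\mu[\Psi]\le\bE\Phi(z,W^z)+Ts+\eps+M\eta\le\Xi+3\eta(T+1/\zeta)+\eps+M\eta.
\]
We let $\eta\to0$ and then $\eps\to0$.
\end{proof}

\subsection{Limit values and the large deviation principle}

\begin{proof}[Proof of Theorem~\ref{t.main}]
The observables $\Phi_k$ are $L$-Lipschitz for $\cut\cdot$, and they are stable by Proposition~\ref{p.stable}. We claim that $\mu[\Phi_k]=V_k(\mu)$ for every type $\mu$ of finite cost. For $k=n$, this holds because the type of the planted model converges to $\mu$. The step from $k$ to $k-1$ is Proposition~\ref{p.onemove} with $T=1/|\beta_k|$, applied to $\Phi_k$ if $\beta_k>0$ and to $-\Phi_k$ if $\beta_k<0$.

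The planted tensor of $\mu_0$ is standard Gaussian and independent of its coloring. By permutation invariance and Hamming continuity,
\[
\lim_\cU\E\Phi_0(y^0,B)=\mu_0[\Phi_0]=V_0(\mu_0).
\]
The right-hand side does not depend on $\cU$, so $\E\Phi_0(y^0,B)$ converges to it. The function $\Phi_0$ is $L/\sqrt N$-Lipschitz for the Euclidean norm. Gaussian concentration and the Borel--Cantelli lemma give almost sure convergence.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t.basic} and~\ref{t.vector}]
Under the assumptions of Section~\ref{ss.concrete}, which cover Theorem~\ref{t.basic}, we apply Theorem~\ref{t.main} conditionally on $(\chi_i)$.

In general, $F_{N,0}$ is a $1$-Lipschitz function of $F_{N,n}$ for the supremum norm over configurations. Let $R$ bound the norm of a spin. In \eqref{e.H}, the expected supremum of the terms of order $l$ is at most
\[
N\,l^{3/2}R^l\sum_j|c^{l,j}|_1\le N\,l^{3/2}R^lD^{3l/2}|\mathsf C_l|^{1/2},
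\]
which is summable in $l$. So we may truncate $\xi$ at a small cost. We next replace $G$ by a Lipschitz function that is uniformly close to it on the range of $m_N$. We finally replace each $\sigma^k_i$ and each $\chi_i$ by the nearest point of a fine finite net in the corresponding support. Each point of a net receives positive mass.

By multilinearity and uniform continuity, these changes alter the mean of $F_{N,0}$ given $(\chi_i)$ by an arbitrarily small amount, uniformly in $N$ and $(\chi_i)$. This conditional mean therefore converges almost surely to a constant. Gaussian concentration given $(\chi_i)$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.ldp}]
Let $\langle\cdot\rangle_N$ be the measure in the statement, and let $G'$ be bounded and continuous. Then $N^{-1}\log\langle e^{NG'(m'_N)}\rangle_N$ is $\beta_1$ times the change in $F_{N,0}$ caused by adding $G'(m'_N)/\beta_1$ to the Mattis interaction. By Theorem~\ref{t.vector}, it converges almost surely to a constant. The variables $m'_N$ take values in a fixed compact set. A countable dense family of functions $G'$ thus gives one event of full probability on which this convergence holds for every $G'$. Bryc's theorem \cite[Theorem~4.4.2]{DZ} yields the result.
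\end{proof}

\end{document}
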